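\documentclass[]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\OO}{\mathcal O}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\ark}{ark}
\DeclareMathOperator{\prk}{prk}
\DeclareMathOperator{\ord}{ord}

\title{On the number of variables in Artin's problem for $p$-adic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Wooley proved in 1998 that $r$ forms of degree $d$ over $\Q_p$ in more than $(rd^2)^{2^{d-1}}$ variables have a nontrivial common zero. We show that a singly exponential number of variables is enough whenever $p>d$: over any finite extension of $\Q_p$, it suffices to have $(d^{O(d^2)}r)^{d+1}$ variables.

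We also show that, for fixed $d<p$, the number of variables needed is $O(r^{2^{\lfloor\log_2d\rfloor}})$. Thus the exponent $2^{d-1}$, which goes back to Leep and Schmidt, can be replaced by one which is at most $d$.

The proof minimizes a cost over weighted integral models of the system. The main tool is an inverse theorem over finite fields: a multilinear form which is biased on a sufficiently uniform variety agrees, modulo the equations of the variety, with a form which is biased on the whole space. The loss in analytic rank is linear, explicit, and independent of the number of equations.
\end{abstract}

\tableofcontents

\section{Introduction}

A classical theorem of Brauer \cite{brauer} states that a system of forms over a $p$-adic field has a nontrivial zero as soon as the number of variables is large in terms of the number of forms and their degrees. For a finite extension $K$ of $\Q_p$, let $v_{d,r}(K)$ be the largest $n$ such that some $r$ forms of degree $d$ in $K[x_1,\ldots,x_n]$ have only the trivial common zero. \emph{Artin's problem} asks for the size of this number. Norm forms give $v_{d,r}(K)\ge rd^2$, and Artin conjectured that equality holds.

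Ax and Kochen \cite{ak} proved the conjecture when $p$ is large in terms of $d$, $r$ and $[K:\Q_p]$. The explicit threshold given by Brown \cite{brown}, for one form over $\Q_p$, is a tower of exponentials in $d$. The conjecture is false in general, as shown by Terjanian \cite{terjanian}. In fact, for each fixed $p$ one has $v_{d,1}(\Q_p)\ge\exp(d^{1-o(1)})$ along an infinite sequence of degrees, see Arkhipov and Karatsuba \cite{arkkar} and Lewis and Montgomery \cite{lm}.

Outside the range of Ax and Kochen, the upper bounds for general $d$ come from refinements of Brauer's diagonalization. Leep and Schmidt \cite{ls} obtained $v_{d,r}(K)=O(r^{2^{d-1}})$ for fixed $d$ and $K$, and the best published bound is the following.

\begin{theorem}[Wooley \cite{wooley}]\label{thm:wooley}
For every prime $p$ we have $v_{d,r}(\Q_p)\le (rd^2)^{2^{d-1}}$.
\end{theorem}

For one form this is $d^{2^d}$. The double exponential is built into the method, which lowers the degree by one unit at the price of squaring the number of equations.

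A second method chooses a good integral model of the system, finds a nonsingular zero over the residue field, and lifts it by Hensel's lemma. It has been successful in low degree, see Birch and Lewis \cite{birchlewis} and Heath-Brown \cite{hb} for quadrics, and Schmidt \cite{schmidt} for cubics. Recently Dietmann \cite{dietmann} proved $v_{3,r}(\Q_p)=O(r^2)$ for $p\ge5$, and Dietmann and Wooley \cite{dw} proved $v_{3,r}(\Q_p)\le30r^2$ for all $p$. These arguments use linear changes of variables, which suffice because a reducible form of degree at most three has a linear factor. The purpose of this paper is to make the second method work in every degree.

\subsection{Summary of the results}

Our main result removes one exponential from Theorem~\ref{thm:wooley} for all primes larger than the degree.

\begin{theorem}[Singly exponential bound]\label{thm:main}
There is an absolute constant $C$ with the following property. Let $d\ge2$, and let $K$ be a finite extension of $\Q_p$ with $p>d$. Any $r$ forms of positive degrees at most $d$ in $K[x_1,\ldots,x_n]$ have a nontrivial common zero in $K^n$, provided that
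\[
n\ge\big(d^{Cd^2}r\big)^{d+1}.
\]
In particular, $v_{d,1}(K)\le\exp(O(d^3\log d))$.
\end{theorem}

The bound depends neither on the ramification of $K$ nor on the size of its residue field. The primes $p\le d$, which are the ones occurring in the exponential lower bounds above, are not covered, see Section~\ref{sec:small}.

If the dependence on $d$ is not made explicit, the exponent of $r$ can be lowered a little further.

\begin{theorem}[Growth in the number of forms]\label{thm:exponent}
For each $d\ge2$ there is a constant $C(d)$ such that the conclusion of Theorem~\ref{thm:main} holds whenever $n\ge C(d)\,r^{2^{\lfloor\log_2d\rfloor}}$.
\end{theorem}

For $d=3$ this is the order $r^2$ of \cite{dietmann,dw}. For $d=4,5,6,7$ it gives the exponent $4$ in place of $8,16,32,64$. Theorem~\ref{thm:exponent} relies on a recent theorem of Chen and Ye \cite{cy}, while Theorem~\ref{thm:main} does not.

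Both results rest on a statement over finite fields, Theorem~\ref{thm:relative}, whose formulation needs the notation of Section~\ref{sec:uniform}. Its closest predecessor is due to Lampert and Ziegler \cite{lz}. They introduced relative rank and regular towers, and proved that bias at least $q^{-c}$ on a regular tower forces relative rank at most $A(1+c)^B$. Their constants $A$ and $B$ are given by recursively defined functions of the degree and of the height of the tower, and they ask for reasonable ones. For the systems that we need, Theorem~\ref{thm:relative} gives a bound linear in $c$, with constant $d^{O(d^2)}$, for the analytic rank of a representative.

\subsection{Organization of the paper}

Section~\ref{sec:models} deduces Theorems~\ref{thm:main} and~\ref{thm:exponent} from a criterion for nonsingular zeros over the residue field, Theorem~\ref{thm:smooth}, and from an explicit bound on partition rank, Proposition~\ref{prop:prk}. Section~\ref{sec:strategy} explains the plan of the proof of the criterion. Uniform systems are introduced in Section~\ref{sec:uniform}, and the inverse theorem is proved in Section~\ref{sec:relative}. Proposition~\ref{prop:prk} is proved in Section~\ref{sec:prk} and Theorem~\ref{thm:smooth} in Section~\ref{sec:layers}. Section~\ref{sec:small} comments on the hypothesis $p>d$.

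\section{Models and proof of Theorems~\ref{thm:main} and~\ref{thm:exponent}}\label{sec:models}

Throughout the paper $d\ge2$ and $p>d$. We denote by $\OO$ the ring of integers of $K$, by $\pi$ a uniformizer, and by $k=\F_q$ the residue field, so that $q\ge3$. We fix a nontrivial additive character $\psi$ of $k$, write $\E$ for the uniform average, and put $[e]=\{1,\ldots,e\}$ and
\[
L=\lfloor\log_2d\rfloor,\qquad \gamma=(2d+2)^{(d+1)^2}.
\]

The \emph{analytic rank} of an $e$-linear form $E$ over $k$ is $\ark E=-\log_q\E\,\psi(E)$. Its \emph{partition rank} $\prk E$ is the least $s$ such that $E$ is a sum of $s$ products of two multilinear forms in complementary nonempty sets of arguments. Let $\sigma(a)$ be the supremum of $\prk E$ over all $e$-linear forms over $k$ with $2\le e\le d$ and $\ark E\le a$.

\begin{proposition}\label{prop:prk}
There is an absolute constant $C_0$ such that $\sigma(a)\le a\,(C_0d^3\log 2a)^d$ for all $a\ge1$.
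\end{proposition}

Our variables will carry weights in $[d]$, and \emph{form} and \emph{degree} refer to these weights. A \emph{system} is a finite list $G$ of forms with degrees in $[d]$. A zero of $G$ is \emph{nonsingular} if the Jacobian matrix has rank $|G|$ there.

\begin{definition}[Layers and relative strength]
For $0\le\ell\le L$, the \emph{layer} $G_\ell$ consists of the members of $G$ with degree in $[2^\ell,2^{\ell+1})$. We put $G_{<\ell}=G_0\cup\cdots\cup G_{\ell-1}$. The \emph{strength} of a form $f$ \emph{relative to} a system $H$ is the least $s$ (possibly infinite) such that $f\equiv\sum_{i=1}^sa_ib_i$ modulo the ideal $(H)$, where the $a_i,b_i$ are forms of positive degree.
\end{definition}

The following is the main technical result.

\begin{theorem}[Nonsingular zeros]\label{thm:smooth}
Let $G$ be a system over $k$, let $\lambda$ be a form of degree one, and let $N_0,\ldots,N_L\ge2$ be real numbers. Assume that
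\begin{enumerate}[label=(H\arabic*)]
\item\label{h1} $|G_\ell|\le N_\ell$ and $N_{\ell-1}\ge\gamma^7N_\ell$ for $1\le\ell\le L$;
\item\label{h2} for $1\le\ell\le L$, every nontrivial linear combination of members of $G_\ell$ of the same degree has strength greater than $d(\sigma(\gamma^4N_\ell)+1)$ relative to $G_{<\ell}$;
\item\label{h3} the forms of $G_0\cup\{\lambda\}$ are linearly independent.
\end{enumerate}
Then $G$ has a nonsingular zero over $k$ at which $\lambda\ne0$.
\end{theorem}

In the rest of this section we take Proposition~\ref{prop:prk} and Theorem~\ref{thm:smooth} for granted.

\subsection{Models and their cost}

Let $f_1,\ldots,f_r\in\OO[x]$ be the given forms, where the variables $x=(x_1,\ldots,x_n)$ have weight one. Define
\begin{equation}\label{eq:N}
N_L=(d+1)^dr,\qquad N_{\ell-1}=N_\ell\cdot\max\{\gamma^7,\ d(\sigma(\gamma^4N_\ell)+2)\},
\end{equation}
and let $\kappa_e=1/N_{\lfloor\log_2e\rfloor}$ for $e\in[d]$. Note that $\kappa_1\le\cdots\le\kappa_d$.

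\begin{definition}[Model]
A \emph{model} consists, for each $e\in[d]$, of a vector $y^{(e)}$ of $J_e\ge0$ new variables of weight $e$, together with $J_e$ equations
\begin{equation}\label{eq:model}
M_e\,y^{(e)}=g^{(e)}.
\end{equation}
Here $M_e$ is a square matrix over $\OO$ with nonzero determinant, and the entries of $g^{(e)}$ are forms of degree $e$ in $\OO[x,y^{(1)},\ldots,y^{(e-1)}]$.

Solving \eqref{eq:model} successively expresses each new variable $y$ as a form $y(x)\in K[x]$. The \emph{ring} of the model is the $\OO$-subalgebra $\mathcal R\subset K[x]$ generated by $x$ and these forms. The model has \emph{level} $m$ if $f_1,\ldots,f_r\in\pi^m\mathcal R$. Its \emph{cost} is $\sum_e\kappa_e\ord_\pi(\det M_e)$.
\end{definition}

We use three properties of models.
\begin{enumerate}[label=(P\arabic*)]
\item\label{p1} If $a\in\mathcal R$ is homogeneous of degree $e\in[d]$, we may adjoin a variable $z$ of weight $e$ and the equation $\pi^tz=a$. The new matrix $M_e$ is block triangular, so the cost grows by $t\kappa_e$.
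\item\label{p2} Models of level $m$ exist, by \ref{p1} applied to the equations $\pi^mz_i=f_i$. The costs form a discrete set of nonnegative numbers, so there is a model of level $m$ of minimum cost.
\item\label{p3} Put $M_e$ in Smith normal form. A unit entry on the diagonal gives a variable which can be eliminated by substitution, without changing the ring or the cost. Hence we may assume that $M_e\equiv0\pmod\pi$ for all $e$.
\end{enumerate}

\subsection{Models of minimum cost}

Fix $m$ and a model of level $m$ of minimum cost, normalized as in \ref{p3}. Let $G$ be the system over $k$ obtained by reducing all the entries of the $g^{(e)}$ modulo $\pi$. It is also the reduction of the equations $g^{(e)}-M_ey^{(e)}$. The first claim bounds its size independently of $m$.

\begin{claim}\label{cl:size}
We have $|G_\ell|<N_\ell$ for $0\le\ell\le L$.
\end{claim}

\begin{proof}
Fix $e$. Take $\pi y^{(e)}$ as new variables in place of $y^{(e)}$, so that $M_e$ becomes $M_e/\pi$. Multiply all equations of degree larger than $e$ by $\pi^d$ to clear denominators. We obtain a model whose ring contains $\pi^{d-m}f_i$ for each $i$. Adjoining the equations $\pi^dz_i=\pi^{d-m}f_i$ restores the level $m$. The cost cannot have decreased, so
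\[
\kappa_eJ_e\le d\Big(r\kappa_d+\sum_{e'>e}\kappa_{e'}J_{e'}\Big).
\]
Descending induction on $e$ gives $r\kappa_d+\sum_e\kappa_eJ_e\le(d+1)^dr\kappa_d=1$. Thus $\sum_\ell|G_\ell|/N_\ell<1$.
\end{proof}

\begin{claim}\label{cl:strength}
The forms of $G_0$ are linearly independent. For $\ell\ge1$, a nontrivial linear combination of members of $G_\ell$ of the same degree has strength at least $N_{\ell-1}/N_\ell$ relative to $G_{<\ell}$.
\end{claim}

\begin{proof}
Suppose that a combination of degree $e$ in layer $\ell\ge1$ has finite relative strength $s$. After invertible row operations over $\OO$, it is the reduction of the first entry $g_1$ of $g^{(e)}$. Lifting the decomposition to $\OO$, we have
\[
g_1\equiv\sum_{i=1}^sa_ib_i+\pi h
\]
modulo the equations $g^{(e')}-M_{e'}y^{(e')}$ with $e'<2^\ell$. The forms $a_i,b_i,h$ only involve variables of weight less than $e$, and we may assume that $\deg a_i\le e/2<2^\ell$.

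Adjoin the equations $\pi z_i=a_i$, and replace the equation $(M_ey^{(e)})_1=g_1$ by
\[
\pi^{-1}(M_ey^{(e)})_1=\sum_{i=1}^sz_ib_i+h.
\]
The forms $y(x)$ do not change, so the new model has level $m$. Its cost exceeds the old one by at most $s/N_{\ell-1}-1/N_\ell$, and this number must be nonnegative. A linear dependence in $G_0$ would allow the same operation with $s=0$, and would lower the cost.
\end{proof}

\begin{proposition}\label{prop:N0}
If $n\ge N_0$, then $f_1,\ldots,f_r$ have a nontrivial common zero over $K$.
\end{proposition}

\begin{proof}
By Claim~\ref{cl:size} we have $|G_0|<n$, so some variable $\lambda=x_j$ is not in the span of $G_0$. By \eqref{eq:N} and the two claims, Theorem~\ref{thm:smooth} applies. Hensel's lemma lifts the resulting zero to a solution $(x,y)$ of \eqref{eq:model} over $\OO$ in which $x_j$ is a unit. All elements of $\mathcal R$ take integral values at $x$, so $f_i(x)\equiv0\pmod{\pi^m}$ for all $i$. Since $m$ is arbitrary and the set of primitive vectors of $\OO^n$ is compact, there is a primitive common zero.
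\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\eta=d^{-2}$. Proposition~\ref{prop:prk} and the inequality $\log t\le d^3t^{1/d^3}$ give $\sigma(a)\le d^{O(d)}a^{1+\eta}$. Hence there is $\Gamma=d^{O(d^2)}$, with $\Gamma\ge1$, such that $N_{\ell-1}\le\Gamma N_\ell^{2+\eta}$. It follows that $\Gamma N_{\ell-1}\le(\Gamma N_\ell)^{2+\eta}$. Since $(2+\eta)^L\le d\exp(1/2d)\le d+1$, we obtain $N_0\le(\Gamma(d+1)^dr)^{d+1}$. Now apply Proposition~\ref{prop:N0}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exponent}]
By \cite[Theorem~1.1]{cy}, for each $e\ge2$ there is a constant $C_e$ such that $\prk E\le C_e\ark E$ for every $e$-linear form $E$ over every finite field. Then \eqref{eq:N} gives $N_{\ell-1}=O_d(N_\ell^2)$, and so $N_0=O_d(r^{2^L})$.
\end{proof}

\section{Strategy to show the existence of nonsingular zeros: Theorem~\ref{thm:smooth}}\label{sec:strategy}

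There are only $L+1$ layers, and passing from one to the next roughly squares $N_\ell$. This is where one exponential is saved. It is essential that the threshold in \ref{h2} depends on $N_\ell$ alone, although the lower layers may contain many more than $N_\ell$ equations.

We count zeros one layer at a time. If the count fails at some layer, Weyl differencing produces a multilinear form $F$ which is biased on the variety $Y$ defined by the polarized lower layers. We then have to show that $F$ has small partition rank modulo the equations of $Y$.

When there are no equations, a decomposition of $F$ can be read off from a Taylor expansion at a suitable point. This idea comes from Cohen and Moshkovitz \cite{cm} and from Kazhdan, Lampert and Polishchuk \cite{klp}. On $Y$, an expansion at $x$ gives a decomposition only modulo the \emph{polars} at $x$ of the equations of $Y$, that is, their partial evaluations at $x$. The polars are too numerous to be counted as factors. Lampert and Ziegler \cite{lz} meet a similar difficulty with their derived towers.

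We remove the polars by repeating the expansion. The next point is chosen among the zeros of the previous polars, and $Y$ is parametrized near it in a way that preserves them. The error then lies in the square of the ideal of polars. After $e+1$ steps, where $e$ is the degree of $F$, it vanishes for reasons of degree.

All the points have to be found over $k$, which may have as few as $d+1$ elements. For this we carry through the induction a hypothesis which counts the points of $Y$ with values in every small graded algebra. It plays the part of the linear forms condition of Green and Tao \cite{gt}.

\section{Test algebras and uniform systems}\label{sec:uniform}

From now on we work over $k$, and all variables have weight one until Section~\ref{sec:weights}. We treat two settings at the same time. In both, a \emph{test algebra} is a finite-dimensional commutative $k$-algebra with a grading of the following kind.
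\begin{itemize}
\item In the \emph{graded setting}, a system is a list of forms on a vector space $V$, with degrees in $[d]$. A test algebra is $A=\bigoplus_{j\ge0}A_j$, with $A_0=k$, generated by $A_1$. We put $V(A)=V\otimes A_1$.
\item In the \emph{multilinear setting}, $V=V_1\times\cdots\times V_e$ with $2\le e\le d$. Each member of a system has as its degree a nonempty set $I\subseteq[e]$, and is multilinear in the blocks $V_i$, $i\in I$. A test algebra is $A=\bigoplus_{I\subseteq[e]}A_I$, with $A_\emptyset=k$, generated by the $A_{\{i\}}$. We require $A_IA_J\subseteq A_{I\cup J}$ if $I\cap J=\emptyset$, and $A_IA_J=0$ otherwise. We put $V(A)=\prod_iV_i\otimes A_{\{i\}}$.
\end{itemize}
A form $g$ defines a map $V(A)\to A_{\deg g}$. A \emph{linear quotient} of $A$ is its quotient by an ideal generated by elements of $A_1$, respectively by elements of the spaces $A_{\{i\}}$.

For a finite-dimensional commutative $k$-algebra $\Lambda$, let $\Lambda^\#$ be the test algebra with a copy of $\Lambda$ in each degree $j\in[d]$, respectively in each degree $I\neq\emptyset$. Then $V(\Lambda^\#)=V\otimes\Lambda$. We also use $\mathcal E=k[\epsilon_1,\ldots,\epsilon_e]/(\epsilon_1^2,\ldots,\epsilon_e^2)$, which is a test algebra in both settings, and equals $k^\#$ in the multilinear one.

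\begin{definition}[Uniform system]
For $x\in V(A)$ put
\[
\nu_{G,A}(x)=q^{\sum_{g\in G}\dim A_{\deg g}}\cdot\one[G(x)=0].
\]
Given $B,T\ge1$, the system $G$ is \emph{$(B,T)$-uniform} if $|\E\,\nu_{G,A}-1|\le q^{-T}$ for every test algebra $A$ with $\dim A\le B$.
\end{definition}

We write $\nu_A$ when $G$ is understood, and $\nu_G=q^{|G|}\one[G=0]$ for the function on $V=V(k^\#)$.

\subsection{Fibres over a linear quotient}

Let $\bar A$ be a linear quotient of $A$. The fibre product $\tilde A=A\times_{\bar A}A$ is a test algebra. Indeed, it is generated by the diagonal copy of $A$ and the elements $(0,\xi)$, where $\xi$ runs over the given generators of the ideal. The space $V(\tilde A)$ consists of the pairs $(x,x')$ in $V(A)$ with the same image in $V(\bar A)$. For a zero $y\in V(\bar A)$ of $G$, define $\omega(y)$ by
\[
\nu_{\bar A}(y)\,\omega(y)=\E_{x\mapsto y}\,\nu_A(x).
\]
The right hand side vanishes if $y$ is not a zero. Comparing the dimensions of the graded pieces of the three algebras, we get
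\begin{equation}\label{eq:moments}
\E\,\nu_{\bar A}\,\omega=\E\,\nu_A,\qquad\E\,\nu_{\bar A}\,\omega^2=\E\,\nu_{\tilde A}.
\end{equation}

\begin{lemma}\label{lem:fibres}
Let $G$ be $(B,T)$-uniform and $2\dim A\le B$. Then
\begin{enumerate}[label=(\roman*)]
\item\label{f1} $\E\,\nu_{\bar A}(\omega-1)^2\le4q^{-T}$;
\item\label{f2} if $\phi$ is a function on $V(\bar A)$ with $|\phi|\le1$, then $|\E\,\nu_A\phi-\E\,\nu_{\bar A}\phi|\le3q^{-T/2}$;
\item\label{f3} if $\phi$ is a function on $V(A)$, then $|\E\,\nu_A\phi|^2\le2\,\E\,\nu_{\tilde A}(x,x')\overline{\phi(x)}\phi(x')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part \ref{f1} follows from \eqref{eq:moments}. The other two parts follow from the Cauchy--Schwarz inequality on $V(\bar A)$ with weight $\nu_{\bar A}$, whose mean is at most $2$. For \ref{f2} apply it to $(\omega-1)\phi$. For \ref{f3} apply it to $\nu_{\bar A}(y)^{-1}\E_{x\mapsto y}\nu_A(x)\phi(x)$.
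\end{proof}

\begin{lemma}\label{lem:singular}
Let $G$ be $(B,T)$-uniform, with $B\ge2d+1$ in the graded setting and $B\ge2^{e+1}$ in the multilinear one. The set $X\subset V$ of singular zeros satisfies $\E\,\nu_G\one_X\le2q^{-T}$.
\end{lemma}

\begin{proof}
Take $A=(k[t]/(t^2))^\#$ and $\bar A=k^\#$. Then $\omega(x)=q^{j}$, where $j$ is the corank of the Jacobian at $x$. Hence $\E\,\nu_G\one_X\le\E\,\nu_G(\omega-1)\le2q^{-T}$ by \eqref{eq:moments}.
\end{proof}

\subsection{Polars}

Let $H$ be a multilinear system and let $x\in V$ be a zero of $H$. The \emph{polar system} $H_x$ is the list of the forms $v\mapsto h(x_{I\setminus J},v_J)$, where $h\in H$ has degree $I$ and $\emptyset\ne J\subseteq I$. It contains $H$. The polynomial $h(x+v)$ is the sum of the polars of $h$.

\begin{lemma}\label{lem:polars}
Let $H$ be $(2^{e+1}B,T)$-uniform, with $B\ge e$ and $T\ge20B^3$. The set $X$ of zeros $x$ for which $H_x$ is not $(B,T/4)$-uniform satisfies $\E\,\nu_H\one_X\le q^{-T/4}$.
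\end{lemma}

\begin{proof}
Let $\dim A\le B$. Consider the test algebra $A^+$ with $A^+_I=\bigoplus_{J\subseteq I}A_J\,\epsilon_{I\setminus J}$, which has dimension at most $2^eB$. Its quotient by the ideal generated by the $A_{\{i\}}$ is $\mathcal E$, and for this quotient $\omega(x)=\E\,\nu_{H_x,A}$. By Lemma~\ref{lem:fibres}\ref{f1}, the zeros with $|\omega(x)-1|>q^{-T/4}$ have $\nu_H$-measure at most $4q^{-T/2}$. A test algebra is determined by the degrees of a basis and by its structure constants, so there are at most $B\,2^{eB}q^{B^3}\le q^{3B^3}$ choices for $A$. Summing over them gives the result.
\end{proof}

\section{Bias on a uniform variety}\label{sec:relative}

In this section we are in the multilinear setting, and $E,F$ denote $e$-linear forms on $V$. The \emph{bias of $F$ relative to $G$} is
\[
\beta_G(F)=\E\,\nu_G\,\psi(F).
\]

\begin{theorem}[Relative bias]\label{thm:relative}
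Let $c\ge1$ and let $G$ be a $(\gamma,\gamma^4c)$-uniform multilinear system. If $\beta_G(F)\ge q^{-c}$, then there is an $e$-linear form $E$ with $E\equiv F$ modulo $(G)$ and $\ark E\le\gamma c$.
\end{theorem}

\subsection{Three inequalities}

Fix all the blocks but one. As a function of the remaining block, $\nu_G$ is a nonnegative multiple of the indicator function of a subspace $U$. The average of $\one_U\psi(F)$ is the density of $U$ if $F$ vanishes on $U$, and is zero otherwise. In particular $0\le\beta_G(F)\le\beta_G(0)$, and $\beta_G(\alpha F)=\beta_G(F)$ for $\alpha\in k^\times$.

The next lemma needs no uniformity. Its second part extends, with the same proof, the subadditivity of analytic rank due to Lovett \cite{lovett}.

\begin{lemma}\label{lem:monotone}
\begin{enumerate}[label=(\roman*)]
\item\label{m1} If $G\subseteq H$, then $\beta_H(F)\ge\beta_G(F)$.
\item\label{m2} $\beta_G(F-E)\ge q^{-\ark E}\beta_G(F)$. In particular, analytic rank is subadditive.
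\end{enumerate}
\end{lemma}

\begin{proof}
For \ref{m1}, add one form at a time and average first over a block which occurs in it. The subspace $U$ shrinks by a factor of at most $q$, and the normalization grows by a factor of $q$. If $F$ vanished on $U$, it vanishes on the smaller subspace.

For \ref{m2}, we have $q^{-\ark E}\beta_G(F)=\E_y\E_x\,\nu_G(x)\psi(F(x)-E(x+y))$. For fixed $y$, the phase is $(F-E)(x)$ plus terms which are multilinear in proper subsets of the blocks. Average first over $x_1$. The terms not involving $x_1$ contribute a factor of modulus one, and the other terms give a nonnegative average. So deleting the former does not decrease the modulus of the average over $x$. Doing the same for $x_2,\ldots,x_e$ leaves $\beta_G(F-E)$.
\end{proof}

For a test algebra $A$ and a linear functional $\tau$ on $A_{[e]}$, put $\beta(A,\tau)=\E\,\nu_{G,A}\,\psi(\tau(F))$.

\begin{lemma}\label{lem:subalgebra}
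Let $G$ be $(B,T)$-uniform and $\dim A\le B$. Let $A'\subseteq A$ be generated by subspaces $A'_{\{i\}}\subseteq A_{\{i\}}$. Then $\beta(A',\tau)\ge\beta(A,\tau)-2eq^{-T}$.
\end{lemma}

\begin{proof}
We shrink one generating space at a time, say $A_{\{1\}}$, and show that the loss is at most $2q^{-T}$. Both algebras have the linear quotient $\bar A=\bigoplus_{I\not\ni1}A_I$. Let $\omega$ and $\omega'$ be the corresponding functions. Over a zero $y\in V(\bar A)$ the remaining equations are linear in $x_1$, so $\omega,\omega'\ge1$.

Let $D$ be the set of $y$ such that $\tau(F)$ vanishes on all the solutions $x_1\in V_1\otimes A_{\{1\}}$. The analogous set for $A'$ contains $D$. Therefore, by \eqref{eq:moments},
\[
\beta(A',\tau)\ge\E\,\nu_{\bar A}\one_D\ge\E\,\nu_{\bar A}\,\omega\one_D-\E\,\nu_{\bar A}(\omega-1)\ge\beta(A,\tau)-2q^{-T}.\qedhere
\]
\end{proof}

\subsection{From points to jets}

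Put $R=(e+1)^{e+1}$ and $\Lambda=k[t]/(t^{e+1})$, and let $[t^e]$ denote the coefficient of $t^e$. The following lemma uses evaluation and interpolation, in the spirit of the work on the stability of analytic rank under field extensions \cite{bl,cy0}.

\begin{lemma}\label{lem:jets}
If $G$ is $(2^{e+1}R,T)$-uniform, then $\beta(\Lambda^\#,[t^e])\ge\beta_G(F)^R-2eq^{-T}-3q^{-T/2}$.
\end{lemma}

\begin{proof}
Let $\mathcal F_w$ be the space of polynomials in $t_0,\ldots,t_e$ of degree at most $w$ in each variable. Let $A$ be the test algebra with $A_I=\mathcal F_{|I|}$. The substitution $t_j\mapsto t$ defines a surjection $A\to\Lambda^\#$.

We first check that this is a linear quotient. Let $Z$ be the kernel of $\mathcal F_1\to\Lambda$. We must show that the kernel of $\mathcal F_w\to\Lambda$ is $Z\mathcal F_{w-1}$ for $1\le w\le e$. Suppose that the monomials $\mu$ and $\mu t_j/t_i$ both lie in $\mathcal F_w$, with $i\neq j$. Let $\mu_0$ be the product of the variables other than $t_i,t_j$ which have exponent $w$ in $\mu$. Then $\mu=t_i\mu_0\mu_1$ with $\mu_1\in\mathcal F_{w-1}$, so
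\[
\mu-\mu t_j/t_i=(t_i\mu_0-t_j\mu_0)\mu_1\in Z\mathcal F_{w-1}.
\]
Such moves connect any two monomials of $\mathcal F_w$ with the same total degree. A monomial of total degree at least $e+1$ is thus congruent to a multiple of $t_0\cdots t_e\in Z$, and hence to zero. So $\mathcal F_w/Z\mathcal F_{w-1}$ has dimension at most $e+1$, as required.

Let $\tau$ be the pullback of $[t^e]$ to $A_{[e]}$. Since $q\ge e+1$, evaluation on a grid with $e+1$ values for each variable embeds $A$ in $(k^R)^\#$. Extend $\tau$ to a functional $(\tau_1,\ldots,\tau_R)$ on $k^R$. Then
\[
\beta((k^R)^\#,\tau)=\prod_{j=1}^R\beta_G(\tau_jF)\ge\beta_G(F)^R.
\]
Both algebras have dimension at most $2^eR$. We pass from $(k^R)^\#$ to $A$ by Lemma~\ref{lem:subalgebra}, and from $A$ to $\Lambda^\#$ by Lemma~\ref{lem:fibres}\ref{f2}.
\end{proof}

\subsection{One expansion}

\begin{proposition}\label{prop:step}
Let $B\ge2^{e+1}R$, $c\ge1$ and $T\ge20B^3+4Rc$. Let $G\subseteq H$ be two $(2^{e+1}B,T)$-uniform systems. Suppose that
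\[
\beta_G(F)\ge q^{-c}\qquad\text{and}\qquad F\in(G)+(H\setminus G)^i
\]
for some $i\ge0$. Then there are a $(B,T/4)$-uniform system $H^+\supseteq G$ and an $e$-linear form $E$ such that
\[
\ark E\le2^e(Rc+1)\qquad\text{and}\qquad F-E\in(G)+(H^+\setminus G)^{i+1}.
\]
\end{proposition}

\begin{proof}
We choose a point, define $E$ by an expansion at that point, and then locate the error.

\medskip
\noindent\emph{Step 1: the point.}
For a zero $x\in V$ of $G$ put
\[
\theta(x)=q^{e|G|}\,\E_{\xi\in V\otimes\Lambda,\ \xi(0)=x}\ \one[G(\xi)=0]\,\psi([t^e]F(\xi)).
\]
Define $\theta_0(x)$ in the same way without the character. Then $|\theta|\le\theta_0$, and $\theta_0(x)=1$ if $x$ is a nonsingular zero of $G$.

The coefficients of the $g(\xi)$, $g\in G$, form a multilinear system over $k$ on $V\otimes\Lambda$. Add to it the forms $h(\xi(0))$ for $h\in H\setminus G$. Lemmas~\ref{lem:monotone}\ref{m1} and~\ref{lem:jets} give
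\[
\E\,\nu_H\theta\ge q^{-Rc}-2eq^{-T}-3q^{-T/2}.
\]
Add also the remaining coefficients of the $h(\xi)$. Lemma~\ref{lem:monotone}\ref{m1}, applied to the zero form, gives $\E\,\nu_H\theta_0\le\E\,\nu_{H,\Lambda^\#}\le1+q^{-T}$.

Let $X$ be the set of zeros $x$ of $H$ which are singular, or for which $H_x$ is not $(B,T/4)$-uniform. Lemmas~\ref{lem:singular} and~\ref{lem:polars} give $\E\,\nu_H\one_X\le2q^{-T}+q^{-T/4}$. Since $\theta_0=1$ at the zeros of $H$ outside $X$,
\[
\E\,\nu_H\one_X\theta_0=\E\,\nu_H\theta_0-\E\,\nu_H+\E\,\nu_H\one_X\le4q^{-T}+q^{-T/4}.
\]
The error terms add up to at most $(2e+8)q^{-T/4}\le q^{-Rc}/3$, and $\E\,\nu_H\le2$. Hence there is a zero $x\notin X$ of $H$ with $|\theta(x)|\ge q^{-Rc}/3\ge q^{-Rc-1}$. We fix it and put $H^+=H_x$.

\medskip
\noindent\emph{Step 2: the form $E$.}
Since $x$ is nonsingular, the polynomials $h(x+v)$, $h\in H$, are part of a system of formal coordinates of $k[[v]]$. Let $\rho(v)$ be the formal map which, in these coordinates, sets the $g(x+v)$ with $g\in G$ to zero and leaves the others unchanged. Thus
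\begin{equation}\label{eq:rho}
g(x+\rho(v))=0\quad(g\in G),\qquad h(x+\rho(v))=h(x+v)\quad(h\in H\setminus G).
\end{equation}
Moreover, $u(v)-u(\rho(v))$ lies in the ideal generated by the $g(x+v)$, $g\in G$, for every power series $u$. Define $E$ as the component of multidegree $(1,\ldots,1)$ of $F(x+\rho(v))$.

In the new coordinates $\rho$ is a linear projection. So it carries the uniform measure on $V\otimes t\Lambda$ to the uniform measure on $\{\zeta\in V\otimes t\Lambda:G(x+\zeta)=0\}$, and
\[
\theta(x)=\E_{\zeta\in V\otimes t\Lambda}\,\psi\big([t^e]F(x+\rho(\zeta))\big).
\]
Write $\zeta=tv+t^2\zeta'$. For a suitable fixed $\zeta'$, the phase is a polynomial $P(v)$ with $|\E_v\psi(P(v))|\ge|\theta(x)|$. It has degree at most $e$, and its part of degree $e$ is that of $F(x+\rho(v))$. Its iterated difference along $h_1\in V_1,\ldots,h_e\in V_e$ is therefore $E(h_1,\ldots,h_e)$. Weyl differencing along these $e$ subspaces gives $|\theta(x)|^{2^e}\le\E\,\psi(E)$, and so $\ark E\le2^e(Rc+1)$.

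\medskip
\noindent\emph{Step 3: the error.}
Write $F=\sum_{g\in G}u_gg+\sum_\mu b_\mu w_\mu$, where each $b_\mu$ is a product of $i$ members of $H\setminus G$, and every summand has multidegree $(1,\ldots,1)$. By \eqref{eq:rho},
\[
F(x+v)-F(x+\rho(v))=\sum_g(u_gg)(x+v)+\sum_\mu b_\mu(x+v)\big(w_\mu(x+v)-w_\mu(x+\rho(v))\big).
\]
Take the components of multidegree $(1,\ldots,1)$. The left hand side gives $F-E$, and the first sum gives $\sum_gu_gg\in(G)$. In the second sum, $b_\mu(x+v)$ lies in $(H^+\setminus G)^i$. The other factor lies in the ideal generated by the polars of $G$, which is contained in $(G)+(H^+\setminus G)$. All these ideals are multihomogeneous. Hence $F-E\in(G)+(H^+\setminus G)^{i+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:relative}]
For $0\le i\le e+1$ put
\[
B_i=2^{(e+1)(e+2-i)}R,\qquad T_i=4^{-i}\gamma^4c,\qquad c_i=(2^{e+1}R)^ic.
\]
We have $2^{e+1}R\le B_i\le\gamma$ and $c_i\le\gamma c$. For $i\le e$ we also have $T_i\ge24\gamma^3c\ge20B_{i+1}^3+4Rc_i$.

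Start with $H^{(0)}=G$ and $F_0=F$. Suppose that $i\le e$, that $H^{(i)}\supseteq G$ is $(B_i,T_i)$-uniform, and that
\[
\beta_G(F_i)\ge q^{-c_i},\qquad F_i\in(G)+(H^{(i)}\setminus G)^i.
\]
Proposition~\ref{prop:step} provides $H^{(i+1)}$ and a form $E_i$ with $\ark E_i\le2^e(Rc_i+1)\le c_{i+1}-c_i$. By Lemma~\ref{lem:monotone}\ref{m2}, the same conditions hold at the next index for $F_{i+1}=F_i-E_i$.

A product of $e+1$ forms of positive degree has degree larger than $e$, so $F_{e+1}\in(G)$. Thus $E=E_0+\cdots+E_e$ is congruent to $F$. By subadditivity, $\ark E\le c_{e+1}\le\gamma c$.
\end{proof}

\section{Partition rank with explicit constants}\label{sec:prk}

For fixed $d$, Proposition~\ref{prop:prk} is weaker than the results of Moshkovitz and Zhu \cite{mz}, Baily and Lampert \cite{bl}, and Chen and Ye \cite{cy}. We include a proof because we need to know the dependence on $d$. It follows the scheme of \cite{cm,mz}: pass to an extension field, find a good point, and expand.

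We use a standard consequence of B\'ezout's inequality \cite{heintz}. The points of $\F_Q^N$ at which $m$ polynomials of degree at most $\delta$ vanish, with independent differentials, lie on components of codimension $m$ whose degrees add up to at most $\delta^m$. So they have density at most $(\delta/Q)^m$. Now take any finite family of polynomials of degree at most $\delta$, with $Q\ge3$. At a point where its Jacobian has rank at least $m$, a random choice of $m$ linear combinations has independent differentials with probability at least $1/2$. Therefore
\begin{equation}\label{eq:bezout}
\text{the common zeros with Jacobian rank at least $m$ have density at most }2(\delta/Q)^m.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:prk}]
Let $E$ be $e$-linear with $\ark E\le a$. For a positive integer $u$ put
\[
Q=q^u,\qquad a'=u^{e-1}a,\qquad m=\lceil2a'\rceil+4\le7a',\qquad\delta=em^e.
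\]
We can choose $u=O(e^3\log2a)$ so that $Q\ge\delta^2$.

Extend $E$ to $\F_Q$. In a basis of $\F_Q$ over $k$, its trace is a sum of $u^e$ scalar multiples of copies of $E$. By subadditivity, the trace has analytic rank at most $u^ea$. Hence the set $S_0$ of the points $x=(x_1,\ldots,x_{e-1})$ over $\F_Q$ with $E(x,\cdot)=0$ has density at least $Q^{-a'}$. Let $\mathcal P_0$ be the family of coordinates of $E(x,\cdot)$.

We construct sets $S_i$ of density at least $(2m)^{-i}Q^{-a'}$, and families $\mathcal P_i$ of degree at most $em^i$ vanishing on $S_i$, for $0\le i\le e$. Let $i<e$. By \eqref{eq:bezout}, the Jacobian of $\mathcal P_i$ has rank at least $m$ on a part of $S_i$ of density at most $2Q^{-a'-2}$, which is at most half of $S_i$. So it has constant rank $j_i<m$ on a subset $S_{i+1}$ of relative density at least $1/2m$. Let $\mathcal P_{i+1}$ consist of $\mathcal P_i$ and all the minors of order $j_i+1$ of this Jacobian.

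Fix $x\in S_e$ and put $j=j_{e-1}$. Choose $P_1,\ldots,P_j$ with independent differentials at $x$, so that the first $j_i$ of them belong to $\mathcal P_i$ for every $i<e$. The quotient of $\F_Q[[v]]$ by the $P_l(x+v)$ is a power series ring. Let $\mathfrak n$ be its maximal ideal.

We claim that the image of $\mathcal P_i$ lies in $\mathfrak n^{e+1-i}$. This is clear for $i=e$. Let $i<e$ and $P\in\mathcal P_i$. By Cramer's rule, $dP$ is a combination of $dP_1,\ldots,dP_{j_i}$ near $x$, modulo the ideal generated by $\mathcal P_{i+1}$. By descending induction, the partial derivatives of $P$ in the quotient ring lie in $\mathfrak n^{e-i}$. Since $P(x)=0$ and $e<p$, the claim follows.

For $i=0$ we obtain, modulo terms of degree larger than $e$ in $v$,
\[
E(x+v,h)\equiv\sum_{l=1}^jP_l(x+v)\,W_l(v,h),
\]
where each $W_l$ is linear in $h$. The $P_l(x+v)$ have no constant term. Taking the component of multidegree $(1,\ldots,1)$ in $v$, we see that $E$ has partition rank at most $2^{e-1}m$ over $\F_Q$. Expand one factor of each product in a basis of $\F_Q$ over $k$, and apply a $k$-linear projection onto $k$. This gives $\prk E\le2^{e-1}mu\le7\cdot2^{e-1}u^ea$.
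\end{proof}

\section{Uniformity of the layers and proof of Theorem~\ref{thm:smooth}}\label{sec:layers}

\subsection{Variables of weight one}

We return to the graded setting. For a form $g$ of degree $j$, let $\tilde g$ be its $j$-fold iterated difference. It is a $j$-linear form with $\tilde g(x,\ldots,x)=j!\,g(x)$. Given a system $G$, let $\tilde G$ be the multilinear system on $V^e$ formed by the $\tilde g(h_I)$, for $g\in G$ and $I\subseteq[e]$ with $|I|=\deg g$.

A multilinear test algebra $A$ is also a graded one, with $A_j=\bigoplus_{|I|=j}A_I$, and then $\nu_{\tilde G,A}=\nu_{G,A}$. So $\tilde G$ is $(B,T)$-uniform whenever $G$ is.

\begin{proposition}\label{prop:layers}
Let $N_0,\ldots,N_L\ge2$, and let $G$ be a system satisfying \ref{h1}, with $G_0$ linearly independent. Assume that, for $\ell\ge1$, every nontrivial combination of members of $G_\ell$ of the same degree has strength greater than $\sigma(\gamma^4N_\ell)$ relative to $G_{<\ell}$. Then $G$ is $(\gamma,N_L)$-uniform.
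\end{proposition}

\begin{proof}
Put $B_\ell=2^{(d+1)(L-\ell)}\gamma\le\gamma^2$. We show by induction that $G_0\cup\cdots\cup G_\ell$ is $(B_\ell,N_\ell)$-uniform. For $\ell=0$ we have $\E\,\nu_{G_0,A}=1$ for every $A$.

Let $\ell\ge1$, and suppose that the statement fails for an algebra $A$ with $\dim A\le B_\ell$. Below, $\nu$ refers to $H=G_{<\ell}$, which is $(B_{\ell-1},N_{\ell-1})$-uniform. Expanding the equations of $G_\ell$ in characters,
\[
\E\,\nu_{H\cup G_\ell,A}=\sum_\tau\E\,\nu_A\,\psi\Big(\sum_{g\in G_\ell}\tau_g(g(x))\Big),
\]
where $\tau=(\tau_g)$ runs over the tuples of linear functionals on the spaces $A_{\deg g}$. There are at most $q^{B_\ell N_\ell}$ tuples, and the term $\tau=0$ is within $q^{-N_{\ell-1}}$ of $1$. Hence, for some $\tau\ne0$, the phase $P_0=\sum_g\tau_g(g(x))$ satisfies
\[
\tfrac12\,|\E\,\nu_A\psi(P_0)|\ge\tfrac14\,q^{-(B_\ell+1)N_\ell}\ge q^{-2\gamma^2N_\ell}.
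\]

Let $e\ge2$ be the largest degree of a form $g$ with $\tau_g\ne0$. Since $p>e$, the $e$-th powers of the elements of $A_1$ span $A_e$. Choose $z\in A_1$ such that
\[
f=\sum_{\deg g=e}\tau_g(z^e)\,g
\]
is a nontrivial combination. In particular $z^e\ne0$.

Put $A^{(0)}=A$, and let $A^{(j)}$ be the fibre product of two copies of $A^{(j-1)}$ over $A^{(j-1)}/(z)$, with $z$ embedded diagonally. Let $\iota_j$ denote the idempotent $(0,1)$ at the $j$-th step. Then
\[
A^{(e)}=\bigoplus_{I\subseteq[e]}z^{|I|}A\prod_{j\in I}\iota_j,
\]
and the points of $V(A^{(e)})$ are the cubes $x+\sum_jh_jz\iota_j$, with $x\in V(A)$ and $h_j\in V$. Applying Lemma~\ref{lem:fibres}\ref{f3} $e$ times replaces $P_0$ by its iterated difference along $h_1z,\ldots,h_ez$, which is $\tilde f(h_1,\ldots,h_e)$. With $c=\gamma^3N_\ell$, we obtain
\[
\tfrac12\,\E\,\nu_{A^{(e)}}\psi(\tilde f)\ge q^{-2^{e+1}\gamma^2N_\ell}\ge q^{-c}.
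\]

The quotient of $A^{(e)}$ by the ideal generated by $A_1$ is $\mathcal E$, with $\epsilon_j=z\iota_j$, because $z^e\ne0$. It sends a cube to $(h_1,\ldots,h_e)$. Since $2\dim A^{(e)}\le2^{e+1}B_\ell\le B_{\ell-1}$, Lemma~\ref{lem:fibres}\ref{f2} gives
\[
\beta_{\tilde H}(\tilde f)\ge2q^{-c}-3q^{-N_{\ell-1}/2}\ge q^{-c}.
\]
By \ref{h1}, the system $\tilde H$ is $(\gamma,\gamma^4c)$-uniform. Theorem~\ref{thm:relative} shows that $\tilde f$ is congruent modulo $(\tilde H)$ to a form of partition rank at most $\sigma(\gamma^4N_\ell)$. Set $h_1=\cdots=h_e=x$ and divide by $e!$. Then $f$ has strength at most $\sigma(\gamma^4N_\ell)$ relative to $H$, a contradiction.
\end{proof}

\subsection{Removing the weights}\label{sec:weights}

Let $y_1,\ldots,y_N$ have weights $w_1,\ldots,w_N\in[d]$. For a positive integer $M$, consider variables $z_{ji}$ of weight one and the map $\varphi$ given by
\[
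y_j=\varphi_j(z)=\sum_{i=1}^Mz_{ji}^{w_j}.
\]
Pullback by $\varphi$ is injective and preserves degrees.

\begin{lemma}\label{lem:weights}
Let $q^M>Nq^{d(N+2s)}$, and let $f$ be a form of degree $e\le d$ in $y$. If $\varphi^*f$ has strength at most $s$ relative to $\varphi^*H$, then $f$ has strength at most $ds$ relative to $H$.
\end{lemma}

\begin{proof}
Write $\varphi^*f=\sum_{h\in H}u_h\,\varphi^*h+\sum_{l=1}^sa_lb_l$. Warning's second theorem \cite{warning} states that polynomials over $\F_q$ with a common zero, whose degrees add up to $D$, vanish on a set of density at least $q^{-D}$. So the common zeros of the $\varphi_j$, $a_l$ and $b_l$ have density at least $q^{-d(N+2s)}$. The points where one of the vectors $(z_{ji})_i$ is zero have density at most $Nq^{-M}$. Hence there is a common zero $z^0$ at which none of these vectors is zero.

Since $w_j<p$, the map $\varphi$ is smooth at $z^0$. It therefore has a formal section $z(y)$, with coefficients in $k$, such that $z(0)=z^0$. Substitute it in the identity above and take the component of weighted degree $e$. The series $a_l(z(y))$ and $b_l(z(y))$ have no constant term, so each of the $s$ products contributes at most $e-1$ products of forms of positive degree.
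\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
Take $M$ large enough for Lemma~\ref{lem:weights} to apply with every $s\le\max_\ell\sigma(\gamma^4N_\ell)+1$. Put $G'=\varphi^*G$ and $\lambda'=\varphi^*\lambda$. By \ref{h2}, the combinations in layer $\ell\ge1$ of $G'$ have strength greater than $\sigma(\gamma^4N_\ell)+1$ relative to $G'_{<\ell}$. Adding the linear form $\lambda'$ to the lower layers decreases this strength by at most one. By \ref{h3} and Proposition~\ref{prop:layers}, both $G'$ and $G'\cup\{\lambda'\}$ are $(\gamma,2)$-uniform.

With respect to $\nu_{G'}$, the zeros of $G'$ have measure at least $1-q^{-2}$. The singular ones have measure at most $2q^{-2}$, by Lemma~\ref{lem:singular}. Those with $\lambda'=0$ have measure at most $(1+q^{-2})/q$. As $q\ge3$, there is a nonsingular zero of $G'$ with $\lambda'\ne0$. By the chain rule, its image under $\varphi$ is a nonsingular zero of $G$ with $\lambda\ne0$.
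\end{proof}

\section{On the primes $p\le d$}\label{sec:small}

Claims~\ref{cl:size} and~\ref{cl:strength} make no use of the hypothesis $p>d$. The obstruction lies in Theorem~\ref{thm:smooth}, which cannot hold for all primes with any choice of thresholds. For example, over $\F_2$ the sextic
\[
\sum_{i=1}^t(x_i^2y_i+x_iy_i^2)(z_i^2w_i+z_iw_i^2)
\]
has strength tending to infinity with $t$, since the codimension of its singular locus does. Yet both factors of every summand vanish at all rational points, so all its rational zeros are singular. Treating the small primes would require a substitute for Theorem~\ref{thm:smooth} modulo a higher power of $\pi$. We do not know whether $v_{d,1}(\Q_p)\le\exp(d^{O(1)})$ holds for all $p$.

\end{document}
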